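\documentclass[10pt]{amsart}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\rd}{\mathrm d}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Absolutely continuous spectrum for power-law random hopping}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Delocalization, absolutely continuous spectrum, power-law random band
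matrix, characteristic flow}

\begin{document}

\begin{abstract}
We study random operators on $\ell^2(\Z^d)$, $d\ge1$, with an i.i.d.\ potential of
bounded density and independent centered hopping amplitudes whose variance decays
like the distance to the power $-\alpha$. For every $d<\alpha<2d$ we prove that the
spectrum is almost surely purely absolutely continuous, at all energies and at any
strength of the potential. This establishes the delocalized phase predicted by
Levitov and by Mirlin, Fyodorov, Dittes, Quezada and Seligman in its whole range of
exponents. For Gaussian hopping we reach the critical decay up to a power of the
logarithm, and show that most eigenvectors in a finite cube are spread over the
entire cube, up to logarithmic factors. The proof applies a characteristic flow and
a Green function comparison to one length scale at a time.
\end{abstract}

\maketitle

\section{Introduction}

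Anderson's argument for localization \cite{And} requires hopping amplitudes on
$\Z^d$ that decay faster than $|x|^{-d}$. Levitov \cite{Lev} argued that for random
amplitudes this restriction is essential, since slower decay produces resonances on
all length scales. Mirlin, Fyodorov, Dittes, Quezada and Seligman \cite{MFDQS}
turned this picture into a phase diagram for \emph{power-law random band matrices}.
If the variance of the amplitudes decays like $|x|^{-\alpha}$, then the states are
predicted to be extended for $\alpha<2d$, however strong the on-site disorder, and
critical at $\alpha=2d$. The range of interest is $d<\alpha<2d$, where the variances
are summable and the model is a fixed operator on $\ell^2(\Z^d)$.

The localized side has long been accessible: Aizenman and Molchanov \cite{AM}
obtain pure point spectrum at strong disorder when the amplitudes are
$O(|x|^{-\alpha/2})$ with $\alpha>2d$. On the delocalized side, the closest result
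is due to von Soosten and Warzel \cite{SW3} and concerns the hierarchical
(ultrametric) analogue of the model. For sufficiently slow decay they prove
H\"older continuity of the spectral measures with every exponent below one, and
delocalization in finite volume. On the lattice, delocalization is known for band
matrices whose bandwidth $W$ grows like a power of the system size
\cite{YY,ER,DYYY}. For Gaussian power-law profiles in $d=1$ and $W\gg1$, Fan, Yang
and Yin \cite{FYY} bound the localization length from below, by $W^C$ for any fixed
$C$ in the range considered here. These results do not determine the spectral type
of a fixed lattice operator. To our knowledge, absolute continuity was not known
for any $\alpha\in(d,2d)$.

\medskip
Our main result, Theorem~\ref{thm:ac}, is that the spectrum is purely absolutely
continuous for all $d\ge1$ and all $\alpha\in(d,2d)$. There is no large or small
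parameter, no energy is excluded, and the hopping need not be Gaussian. In
particular, the Anderson model at any disorder loses all of its point spectrum when
an arbitrarily small multiple of such a hopping term is added.

The technical input is Theorem~\ref{thm:reg}. It states that the local density of
states $f(E,\eta)=\Im G_{00}(E+\ii\eta)$, where $G$ is the resolvent, hardly changes
when $\eta$ is doubled:
\begin{equation}\label{eq:intro}
 \E\int_\R|f(E,\eta)-f(E,2\eta)|\,\rd E\le C\eta^\delta .
\end{equation}
Summing over dyadic $\eta$ gives convergence in $L^1(\R)$, and therefore a density.

\medskip
For a given $\eta$, the proof of \eqref{eq:intro} uses a single length scale $L$. A
cube of side $L$ has $N=L^d$ sites, and the hopping across it has total variance
$t\sim L^{d-\alpha}$ per site. The condition $\alpha<2d$ is exactly what allows us
to choose $L$ with
\[
 N^{-1}\ll\eta\ll t .
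\]
We tile space by such cubes, extract a mean-field block of variance $t$ in each of
them, and freeze everything else into a matrix $A$. The first inequality should make
the resolvent close to the solution $M$ of a matrix Dyson equation. The second
should make $M$ smooth on the scale $\eta$. The difficulty is that almost nothing
is known about $A$. It couples all the blocks, and the density associated with $M$
may have gaps, edges and cusps at unknown places. No stability theory for the Dyson
equation is available in this situation.

We get around this with the key idea of Erd\H os, Henheik and Riabov \cite{EHR}.
Their proof of the local law at a cusp shows that along the characteristic flow the
Ward identity supplies all the stability that is needed, so that the shape of the
density plays no role. The Gaussian component used by the flow (the \emph{zig step})
is then removed by a Green function comparison (the \emph{zag step}). This Zigzag
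strategy originates in \cite{CES}. The characteristic flow goes back to \cite{Pas}
and was developed for local laws in \cite{HL,SW2}, among others. For a single block
our auxiliary ensemble is of Rosenzweig--Porter type; see \cite{SW2,CEH}.

Two further ingredients are needed. First, we measure the error in the local law
relative to $\Im M_{xx}$, so no lower bound on the density is required. The upper
bound comes from Minami's estimate \cite{Min,GV,BHS}. Second, we show that the Ward
identity also forces $M$ to be smooth on average over the energy, for \emph{every}
$A$ (Proposition~\ref{prop:M}). This is a quantitative matrix version of the
monotonicity of the subordination map in Biane's work \cite{Bia}. Since $A$ is
arbitrary, no induction over length scales is necessary.

\subsection*{Notations and conventions}
The letters $a,b,x$ denote lattice sites and $|x|$ is the maximum norm. A
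\emph{box} is a product of integer intervals, and its \emph{sides} are their
cardinalities. For a matrix $X$ we write $X_\Lambda$ for its restriction to
$\Lambda$, $\|X\|_{\rm HS}^2=\sum_{a,b}|X_{ab}|^2$, and $|X|=(X^*X)^{1/2}$. The
constants $c,C>0$ depend only on $d$, $\alpha$ and the constants in
Section~\ref{sec:ass}, unless stated otherwise.

If $X$ is real symmetric and $\omega$ is diagonal with $\Im\omega_a>0$ for all $a$,
then $G=(X-\omega)^{-1}$ is complex symmetric and obeys the \emph{Ward identity}
\begin{equation}\label{eq:ward}
 \sum_a|G_{xa}|^2\Im\omega_a=\Im G_{xx}.
\end{equation}

\section{Main results}

Fix $d\ge1$ and $\alpha\in(d,2d)$. We consider the real symmetric random matrix
\begin{equation}
 H=T+V+\Phi
\end{equation}
indexed by $\Z^d$, where $T$, $V$ and $\Phi$ are independent.

\subsection{Assumptions}\label{sec:ass}

\begin{assumption}[Background and potential]\label{ass:TV}
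The law of the real symmetric matrix $T$ is invariant under lattice shifts, and
$\E T_{0x}^2\le C(1+|x|)^{-\alpha}$. The matrix $V$ is diagonal. Its entries are
i.i.d., have a finite second moment, and have a density bounded by $p_\infty$.
\end{assumption}

\begin{assumption}[Hopping]\label{ass:Phi}
The entries $\Phi_{ab}=\Phi_{ba}$, indexed by unordered pairs of distinct sites, are
independent and centered, and $\Phi_{aa}=0$. The law of $\Phi$ is shift invariant.
For every $p\ge1$ we have $(\E|\Phi_{0x}|^p)^{1/p}\le C_p|x|^{-\alpha/2}$.
\end{assumption}

\begin{assumption}[Lower bound on the variance]\label{ass:low}
There is $c_0>0$ such that $v(x):=\E\Phi_{0x}^2$ satisfies at least one of the
following conditions.
\begin{itemize}
\item[(P)] $v(x)\ge c_0|x|^{-\alpha}$ for all $x\ne0$.
\item[(G)] $\Phi$ is Gaussian and $v(x)\ge c_0|x|^{-2d}\log^{33}(2+|x|)$ for all
$x\ne0$.
\end{itemize}
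\end{assumption}

These assumptions are in force from now on. They imply that $H$ is almost surely
essentially self-adjoint on finitely supported vectors (Lemma~\ref{lem:sa}).

The real power-law random band matrices of \cite{MFDQS}, with any fixed bandwidth,
correspond to $T=0$ and Gaussian $V$ and $\Phi$. They satisfy both (P) and (G).
Another example under (P) is $\Phi_{ab}=\pm g|a-b|^{-\alpha/2}$, with independent
fair signs and any $g>0$. The background $T$ may be the lattice Laplacian plus any
stationary square integrable potential.

\subsection{Regularity of the local density of states}
For a self-adjoint $X$ put $f_x(E,\eta):=\Im(X-E-\ii\eta)^{-1}_{xx}$. This is $\pi$
times the Poisson integral of the spectral measure $\mu_x$ of $X$ at the site $x$,
so $\int_\R f_x\,\rd E=\pi$. For a random matrix $X$ on a finite set $\Lambda$ and
an interval $I$, define
\begin{equation}
 \cD_\eta(X,I):=\frac1{|\Lambda|}\sum_{x\in\Lambda}
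 \E\int_I|f_x(E,\eta)-f_x(E,2\eta)|\,\rd E .
\end{equation}

\begin{theorem}[Regularity]\label{thm:reg}
Let $0<\eta\le1/2$ and let $\Lambda$ be a cube.
\begin{itemize}
\item[(a)] Under {\rm(P)}, if the side of $\Lambda$ is at least
$\eta^{-1/(\alpha-d)}$, then $\cD_\eta(H_\Lambda,\R)\le C\eta^\delta$, where
$\delta=\delta(d,\alpha)>0$.
\item[(b)] Under {\rm(G)}, if $|\Lambda|\ge\eta^{-1}|\log\eta|^{28}$, then
$\cD_\eta(H_\Lambda,\R)\le C|\log\eta|^{-4/3}$.
\end{itemize}
\end{theorem}

\subsection{Absolute continuity and delocalization}

\begin{theorem}[Purely absolutely continuous spectrum]\label{thm:ac}
Under either {\rm(P)} or {\rm(G)}, the spectrum of $H$ on $\ell^2(\Z^d)$ is almost
surely purely absolutely continuous.
\end{theorem}

\begin{theorem}[Eigenvector delocalization]\label{thm:ev}
Assume {\rm(G)}. Let $\Lambda$ be a cube with $n\ge n_0$ sites, where $n_0$ is a
constant, and let $\psi_1,\dots,\psi_n$ be an orthonormal eigenbasis of $H_\Lambda$.
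Then
\[
 \E\,\frac1n\sum_{i=1}^n\sum_{x\in\Lambda}|\psi_i(x)|^2\,
 \mathbf 1\Bigl(|\psi_i(x)|^2\ge\frac{\log^{30}n}{n}\Bigr)
 \le\frac{C}{(\log\log n)^{1/3}} .
\]
\end{theorem}

Thus, with probability tending to one, all but $o(n)$ eigenvectors have mass $o(1)$
on every set of $n/\log^{31}n$ sites.

\begin{remark}[Sharpness and scope]
The exponent $2d$ cannot be increased. Take $T=0$, the random sign model above with
$\alpha>2d$, and $V$ uniform on $[-\lambda,\lambda]$. Then
$\sup_a\sum_b|\Phi_{ab}|^s$ is bounded by a constant for $s\in(2d/\alpha,1)$. By
\cite{AM}, applied conditionally on $\Phi$, the spectrum is pure point for large
$\lambda$. We make no claim about the critical decay $v(x)\sim|x|^{-2d}$, about
short-range models, or about local eigenvalue statistics. The powers of the
logarithm are not optimized.
\end{remark}

\section{Zigzag strategy: Proof of the main results}\label{sec:zigzag}

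\subsection{Input: Density bound and infinite volume limit}
We call a real symmetric random matrix $X$ on a finite set $\Lambda\subset\Z^d$
\emph{regular} if $X-V_\Lambda$ is independent of $V_\Lambda$. The next two lemmas
are proved in Appendix~\ref{app}.

\begin{lemma}[Density bound]\label{lem:dens}
Let $X$ be regular, $G=(X-E-\ii y)^{-1}$ with $y>0$, and let $U\subset\Lambda$. Put
$C_0:=(1+\pi p_\infty)/\log2>1$. Then $\E\Im G_{aa}\le\pi p_\infty$ and
\begin{equation}\label{eq:dens}
 \Prob\Bigl(\sum_{a\in U}\Im G_{aa}>C_0|U|\Bigr)\le e^{-|U|y}.
\end{equation}
If $y\le1/2$, then with probability at least $1-C|\log y|e^{-|U|y}$,
\begin{equation}\label{eq:absG}
 \sum_{a\in U}|G|_{aa}\le C|U|\,|\log y| .
\end{equation}
\end{lemma}

\begin{lemma}[Infinite volume]\label{lem:sa}
Almost surely, $H$ is essentially self-adjoint on finitely supported vectors. For
$\Im z>0$ and cubes $\Lambda$ with $|\Lambda|\to\infty$,
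\[
 \frac1{|\Lambda|}\sum_{x\in\Lambda}
 \E\bigl|(H_\Lambda-z)^{-1}_{xx}-(H-z)^{-1}_{xx}\bigr|\to0 .
\]
\end{lemma}

\subsection{The block ensemble and the zig step}\label{sec:block}
Let a finite set $\Lambda$ be partitioned into \emph{blocks} $Q$ with $|Q|\ge N$.
Let $\cP$ be the set of unordered pairs of distinct sites that lie in a common
block. Let $(W_s)_{s\ge0}$ be the real symmetric matrix whose entries
$(W_s)_{ab}$, $\{a,b\}\in\cP$, are independent Brownian motions with variance
$s/|Q|$, where $Q\ni a,b$. All other entries vanish.

For a matrix $R$, let $\cS[R]$ be the diagonal matrix with entry
$|Q|^{-1}\sum_{b\in Q}R_{bb}$ at each $a\in Q$. Given a real symmetric $A$ and
$t>0$, the matrix Dyson equation is
\begin{equation}\label{eq:mde}
 M(z)=\bigl(A-z-t\,m(z)\bigr)^{-1},\qquad m(z):=\cS[M(z)],\qquad\Im z>0 .
\end{equation}
Since $\cS$ is symmetric and preserves positivity, \eqref{eq:mde} has a unique
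solution with $\Im M>0$ \cite{HRS}. This solution is the Stieltjes transform of a
positive matrix-valued measure whose total mass is the identity
\cite[Proposition~2.1]{AEK}. Hence $M$ is analytic and
\begin{equation}\label{eq:Mfacts}
 \|M(E+\ii y)\|\le\frac1y,\qquad\int_\R\Im M_{xx}(E+\ii y)\,\rd E=\pi,\qquad
 y\mapsto y\Im M_{xx}(E+\ii y)\ \text{is nondecreasing}.
\end{equation}

\begin{proposition}[Zig step]\label{prop:zig}
Let $A$ be deterministic, $K,\rho_*\ge1$ and $z=E+\ii y$. Assume that
\[
 t\le Ky,\qquad Ny\ge K^7,\qquad\max_a\Im m_a(z)\le\rho_*,\qquad
 \zeta:=28\rho_*^2K^{-1/2}<1 .
\]
Then, with probability at least $1-4|\Lambda|e^{-K/32}$,
\[
 \bigl|(A+W_t-z)^{-1}_{xx}-M_{xx}(z)\bigr|\le\zeta\,\Im M_{xx}(z)
 \qquad\text{for all }x\in\Lambda .
\]
\end{proposition}

\begin{proposition}[Smoothness of $M$]\label{prop:M}
For every real symmetric $A$, all $0<y\le t\le1$ and every interval $I$ with
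$1\le|I|<\infty$,
\[
 \frac1{|\Lambda|}\sum_x\int_Iy\,|M'_{xx}(E+\ii y)|\,\rd E\le6|I|\sqrt{y/t}.
\]
\end{proposition}

These are proved in Sections~\ref{sec:zig} and~\ref{sec:M}. Together they give the
regularity estimate for the block ensemble.

\begin{corollary}\label{cor:block}
Fix $D>0$ and let $\eta$ be sufficiently small, depending on $D$ and $p_\infty$.
Assume that
\begin{equation}\label{eq:cond}
 K\ge|\log\eta|^2,\qquad t=K\eta\le1,\qquad N\eta\ge K^7,\qquad
 |\Lambda|\le\eta^{-D}.
\end{equation}
Let $A$ be regular and let $W$ be independent of $(A,V)$. Then
$\cD_\eta(A+W_t,I)\le C|I|K^{-1/2}$ for every interval $I$ with $1\le|I|<\infty$.
\end{corollary}

\begin{proof}
Fix $E$ and write $G(z)=(A+W_t-z)^{-1}$. Put $z_k=E+\ii2^k\eta$ for
$0\le k\le k_0$, where $2^{k_0}\eta\in[1,2)$. Let $\Omega$ be the event that all
entries of $\cS[\Im G(z_k)]$ are at most $C_0$ for all these $k$. Call $A$
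\emph{good} if $\Prob(\Omega\,|\,A)\ge1/2$. The matrix $A+W_t$ is regular, so
\eqref{eq:dens} and Markov's inequality give
\[
 \Prob(A\text{ is not good})\le2(k_0+1)|\Lambda|e^{-N\eta}\le\eta^3 .
\]

Fix a good $A$. We claim that $\max_a\Im m_a(z_k)\le2C_0$ for all $k$. For $k=k_0$
this follows from the first bound in \eqref{eq:Mfacts}. Suppose that it holds for
$k+1$. The monotonicity in \eqref{eq:Mfacts} gives $\max_a\Im m_a(z_k)\le4C_0$, so
Proposition~\ref{prop:zig} applies at $z_k$ with $\rho_*=4C_0$. For small $\eta$ we
have $\zeta\le1/2$, and the exceptional probability is less than $\eta^3$. Hence
some realization of $W_t$ lies in $\Omega$ and also satisfies
$\Im M_{xx}(z_k)\le2\Im G_{xx}(z_k)$ for all $x$. Averaging over blocks proves the
claim for $k$.

Proposition~\ref{prop:zig} therefore applies at $z_0$ and $z_1$ for every good $A$.
On the exceptional events we use $\|G-M\|\le2/\eta$. This yields
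\[
 \E|G_{xx}(z_k)-M_{xx}(z_k)|\le CK^{-1/2}\,\E\Im M_{xx}(z_k)+4\eta^2,\qquad k=0,1 .
\]
By \eqref{eq:Mfacts} and $\eta\le1/K$, the integral of the right-hand side over $I$
is at most $C|I|K^{-1/2}$. Finally,
$|M_{xx}(z_1)-M_{xx}(z_0)|\le\int_\eta^{2\eta}|M'_{xx}(E+\ii y)|\,\rd y$. By
Proposition~\ref{prop:M}, this also contributes at most $C|I|K^{-1/2}$.
\end{proof}

\subsection{Choice of scales and the zag step}\label{sec:scales}
Let $\eta$ be small, and put $\gamma:=\alpha-d$ and $\nu:=(2d-\alpha)/(30d)$. We
define $L$ and $K$ by
\begin{align}
 \text{in case (P):}&\quad
 L:=\bigl\lfloor(c_1/\eta)^{1/(\gamma+\nu)}\bigr\rfloor,\quad K:=L^\nu,\quad
 \text{where }c_1:=\min\{1,2^{-\alpha}c_0\};\label{eq:parP}\\
 \text{in case (G):}&\quad K:=|\log\eta|^4,\quad
 L:=\bigl\lceil(K^7/\eta)^{1/d}\bigr\rceil .\label{eq:parG}
\end{align}
In both cases set
\[
 N:=L^d,\qquad t:=K\eta,\qquad\gamma':=\tfrac12\min\{\gamma,1\},\qquad
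 \ell:=\lceil\eta^{-8/\gamma'}\rceil\ge L .
\]
A box is \emph{moderate} if all its sides lie in $[L,2\ell)$. We partition a
moderate box into boxes $Q$ with sides in $[L,2L)$ and use these as blocks.

The conditions \eqref{eq:cond} then hold with some $D=D(d,\alpha)$. In case (P) this
uses $N\eta\sim L^{30d\nu-\nu}$. Moreover,
\begin{equation}\label{eq:full}
 t/|Q|\le t/N\le v(a-b)\qquad\text{for all distinct }a,b\in Q .
\end{equation}
Indeed, in case (P) we have $t/N\le c_1L^{-\alpha}\le c_0(2L)^{-\alpha}$. In case
(G) we have $t/N\le2^dN^{-2}|\log\eta|^{32}$, whereas
$v(a-b)\ge cN^{-2}|\log\eta|^{33}$.

In case (G), inequality \eqref{eq:full} shows that $H_\Lambda$ has the law of
$A+W_t$ with $A$ as in Corollary~\ref{cor:block}. In case (P) we have to insert the
Gaussian component. Put $r:=L^{1-3\nu}$, and call a pair $\{a,b\}\in\cP$ \emph{near}
if $|a-b|\le r$ and \emph{far} otherwise. Let $Y^0$ equal $\Phi$ on the far pairs
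and zero elsewhere. Then $B:=H_\Lambda-Y^0$ is independent of $Y^0$. Let $Z$ be a
symmetric matrix supported on the far pairs, with independent centered Gaussian
entries of variance $v(a-b)-t/|Q|$. We take $Z$ and $W$ independent of each other
and of $(T,V,\Phi)$, and define
\begin{equation}
 Y^1:=Z+W_t,\qquad\widetilde H:=B+Y^1 .
\end{equation}
Corollary~\ref{cor:block} applies to $\widetilde H$, with $A=B+Z$. We compare
$\widetilde H$ with $H_\Lambda=B+Y^0$ through the observable
\begin{equation}\label{eq:F}
 F_x(X):=\frac{\bigl(f_x(E,\eta)-f_x(E,2\eta)\bigr)^2}{f_x(E,\eta)+f_x(E,2\eta)}
 \le|f_x(E,\eta)-f_x(E,2\eta)| .
\end{equation}

\begin{proposition}[Zag step]\label{prop:zag}
In case {\rm(P)}, for small $\eta$, every moderate box $\Lambda$, every
$x\in\Lambda$ and every $E\in\R$,
\[
 |\E F_x(H_\Lambda)-\E F_x(\widetilde H)|\le C/K .
\]
\end{proposition}

This is proved in Section~\ref{sec:zag}.

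\subsection{Proof of Theorem~\ref{thm:reg}}
Since $\cD_\eta\le2\pi$, we may assume that $\eta$ is small. Let $I=[-R,R]$ with
$1\le R\le K$. We first show that
\begin{equation}\label{eq:window}
 \cD_\eta(H_\Lambda,I)\le
 \begin{cases}C(RK^{-1/2})^{1/2}&\text{in case (P)},\\
 CRK^{-1/2}&\text{in case (G)}.\end{cases}
\end{equation}
Suppose that $\Lambda$ is a moderate box. In case (G) this is
Corollary~\ref{cor:block}. In case (P), the corollary, \eqref{eq:F} and
Proposition~\ref{prop:zag} give
$|\Lambda|^{-1}\sum_x\int_I\E F_x(H_\Lambda)\,\rd E\le CRK^{-1/2}$. The denominator
in \eqref{eq:F} has integral $2\pi$, so the Cauchy--Schwarz inequality yields
\eqref{eq:window}.

A cube as in the theorem has side at least $L$. If it is not moderate, cut it into
boxes with sides in $[\ell,2\ell)$, which are moderate. Let $H'$ be the direct sum
of the restrictions of $H$ to these boxes. For fixed $x$, the fraction of sites $a$
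for which $a+x$ leaves the box containing $a$ is at most
$\min\{1,d|x|/\ell\}\le(d|x|/\ell)^{\gamma'}$. Therefore
\[
 \frac1{|\Lambda|}\E\|H_\Lambda-H'\|_{\rm HS}^2
 \le C\ell^{-\gamma'}\sum_{x\ne0}|x|^{-\alpha+\gamma'}\le C\eta^8 .
\]
For $\Im z\ge\eta$, the resolvent identity and Cauchy--Schwarz give
\[
 \frac1{|\Lambda|}\sum_x\E\bigl|(H_\Lambda-z)^{-1}_{xx}-(H'-z)^{-1}_{xx}\bigr|
 \le C\eta^{-2}\eta^4 .
\]
So $\cD_\eta(H_\Lambda,I)\le\cD_\eta(H',I)+CR\eta^2$. As $\cD_\eta(H',I)$ is an
average of the corresponding quantities for moderate boxes, \eqref{eq:window} holds
for $\Lambda$.

It remains to treat $|E|>R$. We have
$\E\int\lambda^2\mu_x(\rd\lambda)\le\sum_a\E H_{xa}^2\le C$. Hence, for
$y\in\{\eta,2\eta\}$,
\[
 \E\int_{|E|>R}f_x(E,y)\,\rd E\le\pi\,\E\mu_x(|\lambda|>R/2)+\frac{4y}R
 \le CR^{-2}+C\eta .
\]
In case (P) take $R=K^{1/10}$. The total is at most $CK^{-1/5}\le C\eta^\delta$,
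with $\delta=\nu/(5\gamma+5\nu)$. In case (G) take $R=K^{1/6}$. The total is at
most $CK^{-1/3}=C|\log\eta|^{-4/3}$. \qed

\subsection{Proofs of Theorems~\ref{thm:ac} and~\ref{thm:ev}}

\begin{proof}[Proof of Theorem~\ref{thm:ac}]
Let $f_0$ and $\mu_0$ refer to $H$. By Lemma~\ref{lem:sa}, shift invariance and
dominated convergence, for every bounded interval $I$,
\[
 \E\int_I|f_0(E,\eta)-f_0(E,2\eta)|\,\rd E
 =\lim_{|\Lambda|\to\infty}\cD_\eta(H_\Lambda,I).
\]
Apply Theorem~\ref{thm:reg} and let $I$ increase to $\R$. In both cases the bounds
are summable over $\eta=2^{-k}$, so
\[
 \sum_{k\ge1}\|f_0(\cdot,2^{-k})-f_0(\cdot,2^{-k+1})\|_{L^1(\R)}<\infty
 \qquad\text{almost surely}.
\]
Thus $\pi^{-1}f_0(\cdot,2^{-k})$ converges in $L^1(\R)$. It also converges weakly to
$\mu_0$, so $\mu_0$ has a density. By shift invariance, almost surely every $\mu_x$
has a density. The absolutely continuous subspace of $H$ is closed and contains
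every basis vector, so it is all of $\ell^2(\Z^d)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ev}]
Let $\eta=n^{-1}\log^{28}n$, and choose $j$ so that $\eta_1:=2^j\eta$ lies in
$[1/\log n,2/\log n)$. Theorem~\ref{thm:reg}(b) applies at every scale between
$\eta$ and $\eta_1$. Summing over the dyadic ones gives
\begin{equation}\label{eq:ev}
 \frac1n\sum_x\E\|f_x(\cdot,\eta)-f_x(\cdot,\eta_1)\|_{L^1(\R)}
 \le C(\log\log n)^{-1/3}.
\end{equation}
Let $J_x=\{E:f_x(E,\eta)\ge2\log n\}$. Since $f_x(\cdot,\eta_1)\le\log n$, we have
$f_x(\cdot,\eta)\le2|f_x(\cdot,\eta)-f_x(\cdot,\eta_1)|$ on $J_x$. Let $\lambda_i$
be the eigenvalue of $\psi_i$, and recall that
\[
 f_x(E,\eta)=\sum_i\frac{\eta\,|\psi_i(x)|^2}{(E-\lambda_i)^2+\eta^2}.
\]
If $|\psi_i(x)|^2\ge4\eta\log n$, then
$[\lambda_i-\eta,\lambda_i+\eta]\subset J_x$. The $i$-th term then contributes at
least $\frac\pi2|\psi_i(x)|^2$ to $\int_{J_x}f_x(E,\eta)\,\rd E$. Since
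$4\eta\log n\le n^{-1}\log^{30}n$ for large $n$, the claim follows from
\eqref{eq:ev}.
\end{proof}

\section{Characteristic flow: Proof of Proposition~\ref{prop:zig}}\label{sec:zig}

We adapt the stopping time argument of \cite[Section~4]{EHR}. Write $M=M(z)$ and
$m=m(z)$. For $0\le s\le t$ define the characteristic and the resolvent along it by
\[
 \omega_s:=z+(t-s)m,\qquad G_s:=(A+W_s-\omega_s)^{-1}.
\]
Then $G_0=M$, $G_t=(A+W_t-z)^{-1}$ and $\|G_s\|\le1/y$. Since $G_s$ is symmetric,
\[
 \rd W\,G_s\,\rd W=(\cS[G_s]+\mathcal R_s)\,\rd s,\qquad
 \mathcal R_s:=\bigoplus_Q\frac{(G_s)_Q-2\operatorname{diag}(G_s)_Q}{|Q|},\qquad
 \|\mathcal R_s\|\le\frac3{Ny}.
\]
As $\rd\omega_s=-\cS[M]\,\rd s$, It\^o's formula gives
\begin{equation}\label{eq:ito}
 \rd(G_s)_{xx}=\rd\mathcal M_x+
 \bigl(G_s(\cS[G_s-M]+\mathcal R_s)G_s\bigr)_{xx}\rd s,\qquad
 \rd\mathcal M_x=-2\sum_{\{a,b\}\in\cP}(G_s)_{xa}(G_s)_{xb}\,\rd W_{ab},
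\end{equation}
with $\mathcal M_x(0)=0$. Define
\[
 u_s:=\max_x\frac{|(G_s)_{xx}-M_{xx}|}{\Im M_{xx}},\qquad
 \tau:=t\wedge\inf\{s:u_s=1\}.
\]
For $s\le\tau$ we have $\Im(G_s)_{xx}\le2\Im M_{xx}$. By \eqref{eq:ward}, it follows
that $\sum_a|(G_s)_{xa}|^2\le2\Im M_{xx}/y$.

The quadratic variations of the real and imaginary parts of
$\mathcal M_x/\Im M_{xx}$ up to time $\tau$ are therefore at most
$8t/(Ny^2)\le8K^{-6}$. The exponential martingale inequality and a union bound show
that, with probability at least $1-4|\Lambda|e^{-K/32}$,
\begin{equation}\label{eq:mart}
 \sup_{s\le\tau}|\mathcal M_x(s)|\le K^{-5/2}\Im M_{xx}\qquad\text{for all }x .
\end{equation}
The time integral of the term with $\mathcal R_s$ in \eqref{eq:ito} is at most
$6t(Ny^2)^{-1}\Im M_{xx}\le6K^{-6}\Im M_{xx}$.

For the remaining term, averaging over a block gives
$|\cS[G_s-M]_{aa}|\le u_s\Im m_a$. Moreover,
\[
 \frac{\Im m_a}{\Im(\omega_s)_a}=\frac{\Im m_a}{y+(t-s)\Im m_a}
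 \le\frac{\rho_*}{y+(t-s)\rho_*}=:\beta_s .
\]
The Ward identity \eqref{eq:ward} now yields, for $s\le\tau$,
\[
 \bigl|(G_s\cS[G_s-M]G_s)_{xx}\bigr|
 \le u_s\beta_s\sum_a|(G_s)_{xa}|^2\Im(\omega_s)_a\le2u_s\beta_s\Im M_{xx}.
\]
This is the only stability estimate in the argument. On the event \eqref{eq:mart} we
obtain
\[
 u_s\le7K^{-5/2}+2\int_0^s\beta_{s'}u_{s'}\,\rd s',\qquad s\le\tau .
\]
Since $\int_0^t\beta_s\,\rd s\le\log(1+K\rho_*)$, Gronwall's lemma gives
$u_\tau\le7K^{-5/2}(1+K\rho_*)^2\le\zeta<1$. By continuity $\tau=t$, and so
$u_t\le\zeta$. \qed

\section{Green function comparison: Proof of Proposition~\ref{prop:zag}}
\label{sec:zag}

Fix $x$ and $E$, and write $F=F_x$. At this point we have no entrywise bound on the
resolvent better than $1/\eta$. The comparison succeeds because $F$ is homogeneous
of degree one in $f_x$, and because the averaged bound \eqref{eq:absG} holds for
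every interpolating ensemble.

\subsection{Changing one entry}
Let $X$ be real symmetric and let $e=\{a,b\}$ with $a\ne b$. Let $\Delta_e$ have
ones at the positions $(a,b)$ and $(b,a)$, and zeros elsewhere. For
$z\in\{E+\ii\eta,E+2\ii\eta\}$ put $G=(X-z)^{-1}$, $f=\Im G_{xx}$,
$\Gamma_a=|G|_{aa}$, and
\[
 q:=|G_{xa}|^2\Gamma_b+|G_{xb}|^2\Gamma_a,\qquad
 \widetilde q:=|G_{xa}|^2|G_{xb}|^2/f .
\]
Let $\Xi_e(X)$ be the sum of $q+\widetilde q$ over the two values of $z$. By
\eqref{eq:ward} and $\Gamma_a\le1/\eta$, we have $q,\widetilde q\le f/\eta^2$. In
particular $\Xi_e\le4\eta^{-3}$.

\begin{lemma}\label{lem:der}
There are absolute constants $c_*,C>0$ such that $\psi(h):=F(X+h\Delta_e)$ satisfies
\[
 |\psi''(h)|+\eta|\psi'''(h)|\le C\,\Xi_e(X)\qquad\text{for }|h|\le2c_*\eta .
\]
\end{lemma}

\begin{proof}
Fix one of the two values of $z$. Let $\mathbf u=(G_{xa},G_{xb})^{\mathsf T}$, let
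$g$ be the restriction of $G$ to $\{a,b\}$, and let
$J=\bigl(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\bigr)$. The resolvent
expansion reads
\[
 (X+h\Delta_e-z)^{-1}_{xx}=G_{xx}-2hG_{xa}G_{xb}
 +\sum_{k\ge2}(-h)^k\,\mathbf u^{\mathsf T}J(gJ)^{k-1}\mathbf u .
\]
Put $\Theta=\operatorname{diag}(\Gamma_a^{1/2},\Gamma_b^{1/2})$. Since $G$ is
normal, we have $g=\Theta\widehat g\Theta$ with $|\widehat g_{ij}|\le1$, so
$\|\widehat g\|\le2$. Also $\|\Theta J\Theta\|\le1/\eta$ and
$\|\Theta J\mathbf u\|^2=q$. The coefficient of $h^k$, for $k\ge2$, is thus at most
$2(2/\eta)^{k-2}q$ in modulus.

Let $f(h)$ be the imaginary part of the left-hand side. For $|h|\le\eta/4$ we get
\[
 |f''(h)|\le Cq,\qquad|f'''(h)|\le Cq/\eta,\qquad
 |f'(h)|\le2|G_{xa}G_{xb}|+C\eta q\le Cf/\eta .
\]
If $c_*$ is small and $|h|\le2c_*\eta$, then $f/2\le f(h)\le2f$ and
$|f'(h)|^2/f(h)\le C(\widetilde q+q)$.

The $k$-th order derivatives of $(f_1-f_2)^2/(f_1+f_2)$ are bounded by
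$C(f_1+f_2)^{1-k}$ for $f_1,f_2>0$ and $k\le3$. Let $f_1(h)$ and $f_2(h)$ correspond
to the two values of $z$. By the chain rule and $|f_j'|\le Cf_j/\eta$,
\[
 |\psi''|+\eta|\psi'''|\le C\sum_{j=1,2}
 \Bigl(|f_j''|+\frac{|f_j'|^2}{f_j}+\eta|f_j'''|\Bigr)\le C\,\Xi_e(X).\qedhere
\]
\end{proof}

\subsection{Interpolation}
The matrices $Y^0$ and $Y^1$ have independent centered entries indexed by $\cP$.
Their variances agree on far pairs and differ by at most $t/N$ on near pairs. All
their entries have $L^p$ norms at most $C_pw$, where
\[
 w:=r^{-\alpha/2}\le L^{-\alpha/2+3d\nu}.
\]
We have $\eta\sim L^{-\gamma-\nu}$ and $\gamma-\alpha/2=\alpha/2-d=-15d\nu$. Hence
\begin{equation}\label{eq:small}
 w/\eta\le CL^{-11d\nu},\qquad Nw^3/\eta^2\le CL^{-4d\nu}.
\end{equation}

We use the Bernoulli interpolation of Knowles and Yin \cite{KY}. For
$\theta\in[0,1]$, and independently for each $e\in\cP$, let $Y^\theta_e$ equal
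$Y^1_e$ with probability $\theta$ and $Y^0_e$ otherwise. Put $H^\theta=B+Y^\theta$.
This matrix is regular. Let $\phi_e(h)$ be the value of $F(H^\theta)$ when
$Y_e^\theta$ is replaced by $h$. With fresh independent copies $\widehat Y^j_e$ of
$Y^j_e$,
\[
 \frac{\rd}{\rd\theta}\E F(H^\theta)
 =\sum_{e\in\cP}\E\bigl[\phi_e(\widehat Y_e^1)-\phi_e(\widehat Y_e^0)\bigr].
\]
Expand $\phi_e$ to second order at $h=0$. The terms of order zero cancel, those of
order one vanish, and those of order two cancel on far pairs. Thus
\begin{equation}\label{eq:taylor}
 \Bigl|\frac{\rd}{\rd\theta}\E F(H^\theta)\Bigr|
 \le\frac tN\sum_{e\text{ near}}\E|\phi_e''(0)|
 +\sum_{e\in\cP}\sum_{j=0,1}\E\Bigl[|\widehat Y_e^j|^3
 \sup_{|h|\le|\widehat Y_e^j|}|\phi_e'''(h)|\Bigr].
\end{equation}
On the event that $|Y_e^\theta|$, $|\widehat Y_e^0|$ and $|\widehat Y_e^1|$ are at
most $c_*\eta$, we apply Lemma~\ref{lem:der} with $X=H^\theta$. The complement has
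probability at most $C_p(w/\eta)^p$ for every $p$. There we use the bound
$|\phi_e''|+\eta|\phi_e'''|\le C\eta^{-3}$, which holds for all $h$ because $X$ is
arbitrary in the lemma. There are at most $\eta^{-2D}$ pairs, so by
\eqref{eq:small} these exceptional events contribute $O(\eta)$ in total. Since
$\widehat Y^j_e$ is independent of $H^\theta$, we arrive at
\begin{equation}\label{eq:gft}
 \Bigl|\frac{\rd}{\rd\theta}\E F(H^\theta)\Bigr|
 \le\frac{Ct}N\,\E\sum_{e\text{ near}}\Xi_e(H^\theta)
 +\frac{Cw^3}\eta\,\E\sum_{e\in\cP}\Xi_e(H^\theta)+C\eta .
\end{equation}

Let $\cP'$ be either $\cP$ or the set of near pairs, and put
$U_a=\{b:\{a,b\}\in\cP'\}$. For each of the two values of $z$, the Ward identity
gives
\begin{equation}\label{eq:sumq}
 \sum_{e\in\cP'}(q+\widetilde q)
 \le\frac f\eta\Bigl(\max_a\sum_{b\in U_a}\Gamma_b+\frac1\eta\Bigr).
\end{equation}
If $\cP'=\cP$, then $U_a$ is contained in a block, whose size lies in $[N,2^dN]$.
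For near pairs, $U_a$ is contained in a deterministic subset of $\Lambda$ with
exactly $N':=\lceil3^dL^{d-3\nu}\rceil$ elements. For small $\eta$ we have
$N\ge N'\ge K/\eta$. By \eqref{eq:absG} and a union bound, the bracket in
\eqref{eq:sumq} is at most $CN|\log\eta|$ in the first case and $CN'|\log\eta|$ in
the second, outside an event whose probability is smaller than any power of $\eta$.
Lemma~\ref{lem:dens} also gives $\E f\le\pi p_\infty$. Inserting these bounds in
\eqref{eq:gft} and using \eqref{eq:small}, we find
\[
 \Bigl|\frac{\rd}{\rd\theta}\E F(H^\theta)\Bigr|
 \le C|\log\eta|\Bigl(\frac{KN'}N+\frac{Nw^3}{\eta^2}\Bigr)+C\eta
 \le C|\log\eta|\,L^{-2\nu}+C\eta\le\frac CK .
\]
Integration over $\theta\in[0,1]$ completes the proof. \qed

\section{Smoothness of the Dyson equation: Proof of Proposition~\ref{prop:M}}
\label{sec:M}

Let $z=E+\ii y$ and $\omega=z+tm(z)$, so that $M=(A-\omega)^{-1}$. Primes denote
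derivatives in $z$. Put
\[
 y_a:=\Im\omega_a=y+t\Im m_a,\qquad\vartheta_a:=|\omega_a'|/y_a,\qquad
 p_{ab}:=|M_{ab}|^2=p_{ba}.
\]
The quantities $\omega_a'$, $y_a$ and $\vartheta_a$ are constant on blocks. In a sum
over $a$ against any function of them, we may therefore replace $M_{aa}$ by $m_a$
and $M'_{aa}$ by $m'_a$. The Ward identity and differentiation of \eqref{eq:mde}
give
\begin{equation}\label{eq:two}
 \sum_bp_{ab}y_b=\Im M_{aa},\qquad M'_{aa}=\sum_bM_{ab}^2\,\omega_b',\qquad
 tm_a'=\omega_a'-1 .
\end{equation}
Introduce
\[
 \mathcal J:=\sum_a\Re\omega_a',\qquad
 \mathcal E:=\sum_{a,b}p_{ab}y_ay_b(\vartheta_a-\vartheta_b)^2 .
\]
Multiply the second identity in \eqref{eq:two} by $t\overline{\omega_a'}$, sum over
$a$, and take the real part. Using the other two identities, we get
\begin{align*}
 \sum_a|\omega_a'|^2-\mathcal J
 &\le t\sum_{a,b}p_{ab}y_ay_b\vartheta_a\vartheta_b
 =t\sum_ay_a\vartheta_a^2\Im m_a-\frac t2\mathcal E\\
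 &=\sum_a|\omega_a'|^2-y\sum_ay_a\vartheta_a^2-\frac t2\mathcal E .
\end{align*}
The leading terms cancel, and what remains is
\begin{equation}\label{eq:key}
 y\sum_ay_a\vartheta_a^2+\frac t2\,\mathcal E\le\mathcal J .
\end{equation}

The right-hand side of \eqref{eq:key} is a total derivative in $E$. To integrate it,
note that $|M_{aa}|^2\le\Im M_{aa}/y_a$ by \eqref{eq:two}. Averaging over a block
gives $|m_a|^2\le\Im m_a/y_a\le1/t$. Hence $|\omega_a-z|\le\sqrt t$, and
\begin{equation}\label{eq:J}
 \int_I\mathcal J\,\rd E\le|\Lambda|\,(|I|+2\sqrt t)\le3|\Lambda||I| .
\end{equation}

By \eqref{eq:two} again,
\[
 \sum_a|M'_{aa}|\le\sum_{a,b}p_{ab}y_b\vartheta_b
 \le\sum_a\vartheta_a\Im m_a+\sum_{a,b}p_{ab}y_b|\vartheta_a-\vartheta_b| .
\]
We apply Cauchy--Schwarz to both sums. For the first we use $\Im m_a\le y_a/t$. For
the second we use $\sum_{a,b}p_{ab}y_b/y_a=\sum_a\Im m_a/y_a\le|\Lambda|/t$.
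Together with \eqref{eq:key}, this gives
\[
 \sum_a|M'_{aa}|\le\Bigl(\frac{\mathcal J}{yt}\sum_a\Im m_a\Bigr)^{1/2}
 +\frac{(2|\Lambda|\mathcal J)^{1/2}}t .
\]
Integrate over $I$, and use Cauchy--Schwarz once more with \eqref{eq:J} and
$\int_\R\Im m_a\,\rd E=\pi$. We conclude that
\[
 \frac y{|\Lambda|}\sum_a\int_I|M'_{aa}|\,\rd E
 \le\sqrt{3\pi|I|}\,\sqrt{\frac yt}+\sqrt6\,|I|\,\frac yt
 \le6|I|\sqrt{\frac yt}.\qquad\qed
\]

\appendix
\section{Technical lemmas}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:dens}]
We use the following form of Minami's estimate \cite{Min}, proved for all orders in
\cite{GV,BHS}. Let $X-V_\Lambda$ be a deterministic self-adjoint matrix, and let the
entries of $V$ be i.i.d.\ with density at most $p_\infty$. Then, for $\Im z>0$ and
$U'\subset\Lambda$,
\[
 \E\det\bigl((\Im G(z))_{U'}\bigr)\le(\pi p_\infty)^{|U'|}.
\]
By conditioning, this holds for every regular $X$. The case $|U'|=1$ is the first
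claim.

The matrix $P=y(\Im G)_U$ satisfies $0\le P\le1$, so
$2^{\operatorname{Tr}P}\le\det(1+P)$. Expanding the determinant in principal minors
gives
\[
 \E\,2^{\operatorname{Tr}P}\le\sum_{U'\subset U}(\pi p_\infty y)^{|U'|}
 \le e^{\pi p_\infty y|U|}.
\]
Markov's inequality yields \eqref{eq:dens}.

For \eqref{eq:absG}, let $z=E+\ii y$ and $\lambda\in\R$. If $|\lambda-z|<1$, choose
$k\ge0$ with $2^ky\le|\lambda-z|<2^{k+1}y$. Then
$|\lambda-z|^{-1}\le5\Im(\lambda-E-\ii2^ky)^{-1}$. By the spectral theorem,
\[
 |G(z)|_{aa}\le1+5\sum_{k\ge0:\,2^ky<1}\Im G_{aa}(E+\ii2^ky).
\]
Now apply \eqref{eq:dens} to each of these $O(|\log y|)$ terms.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sa}]
The first part is the standard finite trace argument. Let $\delta_x$ denote the
basis vectors. We have $\E\|H\delta_0\|^2<\infty$, so almost surely $H$ is a
symmetric operator on the space $c_c$ of finitely supported vectors. For a bounded
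operator $X$ that depends measurably and shift covariantly on $H$, put
$\|X\|_2^2=\E\|X\delta_0\|^2$. Shift invariance gives $\|X\|_2=\|X^*\|_2$.

Let $P$ be the orthogonal projection onto the orthogonal complement of
$(H-\ii)c_c$. Let $H^{(k)}$ be obtained from $H$ by deleting all entries with
$|a-b|>k$ or $|H_{ab}|>k$. It is bounded, self-adjoint and covariant. Since
$P(H-\ii)\delta_0=0$,
\[
 \|P\|_2^2\le\|(H^{(k)}+\ii)P\|_2^2=\|P(H^{(k)}-\ii)\|_2^2
 \le\E\|(H^{(k)}-H)\delta_0\|^2\longrightarrow0\qquad(k\to\infty).
\]
So $P=0$ almost surely. The same holds with $-\ii$ in place of $\ii$, which proves
essential self-adjointness.

Let $\Lambda_k$ be any boxes with $\Lambda_k\supset[-k,k]^d\cap\Z^d$, and extend
$H_{\Lambda_k}$ by zero. Then $H_{\Lambda_k}\varphi\to H\varphi$ for
$\varphi\in c_c$. As $c_c$ is a core, we have strong resolvent convergence
\cite[Theorem~VIII.25]{RS}. By dominated convergence,
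$\E|(H_{\Lambda'}-z)^{-1}_{00}-(H-z)^{-1}_{00}|$ tends to zero as $k\to\infty$,
uniformly over boxes $\Lambda'\supset[-k,k]^d\cap\Z^d$. Apply this with
$\Lambda'=\Lambda-x$ and use shift invariance. For fixed $k$, the fraction of sites
$x\in\Lambda$ within distance $k$ of the boundary tends to zero, and the second
claim follows.
\end{proof}

\end{document}
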